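\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bbA}{\mathbb A}
\newcommand{\calO}{\mathcal O}
\newcommand{\calH}{\mathcal H}
\newcommand{\gra}{\mathfrak a}
\newcommand{\grf}{\mathfrak f}
\newcommand{\grn}{\mathfrak n}
\newcommand{\grp}{\mathfrak p}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Eigenvalues of large multiplicity on closed hyperbolic surfaces}
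\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colbois and Colin de Verdi\`ere [Comment.\ Math.\ Helv., 1988] constructed closed hyperbolic surfaces of genus $g$ whose first Laplace eigenvalue has multiplicity of order $\sqrt g$. This is the order predicted by Colin de Verdi\`ere's conjecture, and it is also the most that symmetry can force on any eigenvalue. We construct closed hyperbolic surfaces of arbitrarily large genus on which the eigenvalue $1/4$ has multiplicity at least $cg^{2/3}/\log g$. The same bound is attained in every cocompact arithmetic commensurability class, for a set of eigenvalues dense in $[1/4,\infty)$. If Selberg's eigenvalue conjecture holds, then $1/4$ is the first eigenvalue of the former surfaces, and Colin de Verdi\`ere's conjecture fails by a power of $g$ already for hyperbolic metrics. The proof compares the ray class numbers of a totally real field and of a quadratic extension, at moduli taken from a Lucas sequence.
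\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed connected orientable hyperbolic surface of genus $g=g(X)$. We write $m(X,\lambda)$ for the multiplicity of $\lambda$ as an eigenvalue of the Laplacian on functions on $X$, and $\lambda_1(X)$ for the smallest positive eigenvalue. We are concerned with the question of how fast $m(X,\lambda)$ can grow with $g$ when $\lambda$ stays bounded.

The case that has received the most attention is $\lambda=\lambda_1(X)$. Colin de Verdi\`ere \cite{CdV} conjectured that the largest multiplicity of the first eigenvalue on a surface is one less than its chromatic number. In genus $g$ this would give
\begin{equation}\label{eq:CdV}
m(X,\lambda_1(X))\leq \frac{5+\sqrt{48g+1}}{2}.
\end{equation}
After earlier work of Burger and Colbois \cite{BC}, this order of magnitude was shown to occur in every genus.

\begin{thm}[Colbois and Colin de Verdi\`ere \cite{CC}]
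For every $g\geq 3$ there is a closed hyperbolic surface $X$ of genus $g$ with $m(X,\lambda_1(X))=\lfloor (1+\sqrt{8g+1})/2\rfloor$.
\end{thm}

Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{FGPP} found hyperbolic surfaces of genus $10$ and $17$ that violate \eqref{eq:CdV}. Their examples leave the order of growth undecided. The upper bounds are much larger than $\sqrt g$. S\'evennec \cite{Sev} proved that $m(X,\lambda_1(X))\leq 2g+3$, and Letrouit and Machado \cite{LM} obtained $O(g/\log\log g)$ when the injectivity radius is bounded below.

The exponent $1/2$ is a natural barrier, whichever eigenvalue is considered. Suppose that $X$ covers a hyperbolic orbifold with degree $k$, so that $k\leq 168(g-1)$. Decompose the permutation representation of the covering as $\bigoplus_\tau\tau^{\oplus m_\tau}$ with distinct irreducible $\tau$. The spectrum of $X$ then consists of $m_\tau$ copies of the $\tau$-twisted spectrum of the orbifold, for each $\tau$. Since $m_\tau\leq\dim\tau$ and $\sum m_\tau\dim\tau=k$, we have $m_\tau\leq\sqrt k$. Thus isometries and coverings only force multiplicities of size $O(\sqrt g)$. The corresponding barrier for graphs is discussed by Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ}. In this paper we pass it by making a large number of inequivalent representations share one eigenvalue.

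To state the result, let $F$ be a totally real field of degree $d$, with ring of integers $O_F$ and real places $v_0,\dots,v_{d-1}$. Let $D$ be a quaternion division $F$-algebra that is split at $v_0$ and ramified at the other real places, and let $\Nr$ be its reduced norm. For a maximal order $\calO\subset D$ and a nonzero ideal $\gra\subseteq 3O_F$, put
\begin{equation}
\calO^1(\gra):=\{\gamma\in 1+\gra\calO\mid \Nr(\gamma)=1\},\qquad X(\calO,\gra):=\calO^1(\gra)\backslash\calH,
\end{equation}
where $\calH$ is the upper half plane. By Minkowski's lemma, applied to left multiplication on the $\Z$-lattice $\calO$, the group $\calO^1(\gra)$ is torsion free. Hence $X(\calO,\gra)$ is a closed hyperbolic surface. We call it a \emph{principal congruence surface} attached to $D$.

\begin{thm}\label{thm:main}
Let $F$ and $D$ be as above. There is a dense subset $\Lambda\subset[1/4,\infty)$, containing $1/4$ if $F=\Q$, with the following property. For each $\lambda\in\Lambda$ there are constants $c,C>0$ and principal congruence surfaces $X_1,X_2,\dots$ attached to $D$ whose genera satisfy $g_j\to\infty$ and $g_{j+1}\leq Cg_j$, and such that
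\begin{equation}\label{eq:main}
m(X_j,\lambda)\geq c\,\frac{g_j^{2/3}}{\log g_j}\qquad\text{for all } j.
\end{equation}
\end{thm}

To our knowledge, these are the first closed hyperbolic surfaces on which a bounded eigenvalue is shown to have multiplicity at least $g^{1/2+\delta}$ for a fixed $\delta>0$.

\begin{cor}\label{cor:cover}
Every closed arithmetic hyperbolic surface has a sequence of finite coverings of unbounded genus satisfying \eqref{eq:main} for some fixed $\lambda$ and $c>0$. There is also a sequence of Hurwitz surfaces with this property.
\end{cor}

Recall that Selberg's eigenvalue conjecture \cite{Sel} asserts that every Maass cusp form for a congruence subgroup of $\SL_2(\Z)$ has eigenvalue at least $1/4$.

\begin{cor}\label{cor:Selberg}
Assume Selberg's eigenvalue conjecture. Then there is $c>0$ such that for every sufficiently large $x$, some closed hyperbolic surface $X$ of genus at most $x$ satisfies
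\[m(X,\lambda_1(X))\geq c\,x^{2/3}/\log x.\]
In particular, \eqref{eq:CdV} is false for hyperbolic surfaces even if its right hand side is replaced by $O(g^{\alpha})$ with any $\alpha<2/3$.
\end{cor}

Theorem~\ref{thm:main} and Corollary~\ref{cor:cover} are unconditional. For the first eigenvalue we fall short of an unconditional result: without Selberg's conjecture, the bound of Kim and Sarnak \cite{KS} only places $\lambda_1$ of the surfaces in question in the interval $[975/4096,\,1/4]$.

The eigenfunctions that we use are classical. They come from Hecke characters of a quadratic extension $L/F$ by the construction of Maass \cite{Maass}, in the form given by Jacquet and Langlands \cite{JL}. Their role in the spectrum of the norm one group of $D$ was determined by Labesse and Langlands \cite{LL}. It is also well known that such forms produce multiple eigenvalues on noncompact congruence surfaces, notably at $1/4$; see Sarnak \cite{Sar} and Humphries \cite{Hum}. For instance, the class group of a real quadratic field of discriminant $N$ supplies at most $N^{1/2+o(1)}$ representations, each contributing about $N$ eigenfunctions at principal level $N$. The area is of order $N^3$, so the exponent is again $1/2$.

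We keep $L$ fixed and use ray class characters instead. Their number is governed by the order of a relative unit $\ve$ modulo the level $\grn$. We choose $\grn$ to divide $\ve^n-\ve^{-n}$, which makes this order logarithmic in $\Nm(\grn)$. Such moduli are a standard source of real quadratic orders with large class number, and they are also behind the short periods of quantized cat maps used by Faure, Nonnenmacher and De Bi\`evre \cite{FND}. Here they give about $\Nm(\grn)/\log\Nm(\grn)$ representations per connected component of the adelic quotient. Each representation contributes about $\Nm(\grn)$ eigenfunctions, while the genus is of order $\Nm(\grn)^3$.

The plan of the paper is the following. Section~\ref{sec:dihedral} recalls what is needed about dihedral representations and bounds their spaces of fixed vectors from below. In Section~\ref{sec:ray} we choose the levels and compare the ray class numbers. The theorem and its corollaries are proved in Section~\ref{sec:proof}. In Section~\ref{sec:sharp} we show that over $\Q$, dihedral representations cannot give an exponent larger than $2/3$ in these families.

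\section{Dihedral representations}\label{sec:dihedral}

Keep $F$ and $D$ as in the introduction, and fix a maximal order $\calO$. A hat denotes the profinite completion of an order, or the ring of finite adeles of an algebra. For a number field $K$ and a nonzero ideal $\gra\subseteq O_K$, let $\Cl_\gra(K)$ be the ray class group modulo $\gra$ with no sign conditions, and $h_\gra(K)$ its order. We write $h^+_\gra(K)$ for the order of the narrow ray class group, $h(K)$ for the class number, and $\Nm(\gra)=\abs{O_K/\gra}$. The basic facts on quaternion orders used below can be found in \cite{Voight}.

For a nonzero ideal $\gra\subseteq 3O_F$, put
\[U(\gra):=\wh\calO^\times\cap(1+\gra\wh\calO),\qquad U_\infty:=\R^\times\mathrm{SO}(2)\times\prod_{i=1}^{d-1}D_{v_i}^\times,\]
and consider
\[Z(\gra):=D^\times\backslash D_\bbA^\times/U_\infty U(\gra)\simeq D_+^\times\backslash\big(\calH\times\wh D^\times/U(\gra)\big).\]
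Here $D_+^\times$ is the group of elements with totally positive reduced norm. Let $E(\gra,\lambda)$ be the space of complex valued functions on $Z(\gra)$ that pull back to $\lambda$-eigenfunctions of the Laplacian on each copy of $\calH$.

\begin{lem}\label{lem:component}
For each $\lambda$, there is a maximal order $\calO'\subset D$ such that
\[m(X(\calO',\gra),\lambda)\geq \dim E(\gra,\lambda)/h^+_\gra(F).\]
\end{lem}

\begin{proof}
By strong approximation and the Hasse--Schilling norm theorem, the reduced norm identifies the set of connected components of $Z(\gra)$ with $F_+^\times\backslash\wh F^\times/\Nr(U(\gra))$. Each completion $\calO_\grp$ contains the ring of integers of the unramified quadratic extension of $F_\grp$. The norm of this extension is surjective on units, and on units congruent to $1$ modulo $\grp^k$ for each $k\geq1$. Hence $\Nr(U(\gra))$ contains $\wh O_F^\times\cap(1+\gra\wh O_F)$, and there are at most $h^+_\gra(F)$ components.

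The component indexed by $x\in\wh D^\times$ is $\Gamma_x\backslash\calH$ with $\Gamma_x=D_+^\times\cap xU(\gra)x^{-1}$. This group contains $\calO_x^1(\gra)$, where $\calO_x:=D\cap x\wh\calO x^{-1}$ is a maximal order. Eigenfunctions on the component therefore pull back injectively to $X(\calO_x,\gra)$. It remains to take a component with the largest eigenspace.
\end{proof}

Let $L/F$ be a quadratic field extension with nontrivial automorphism $\sigma$ and quadratic character $\chi$. All Hecke characters are assumed unitary. If $\theta$ is a Hecke character of $L$ and $v$ is a place of $F$, we write $\theta_v$ for its restriction to $L_v^\times$, where $L_v:=L\otimes_FF_v$. We use the following results from \cite[\S\S4, 5, 12, 14--16]{JL}.

\begin{thm}[Jacquet and Langlands]\label{thm:JL}
Suppose that $\theta\neq\theta^\sigma$. There is a cuspidal automorphic representation $\pi(\theta)$ of $\GL_2(\bbA_F)$, with central character $\chi\cdot\theta|_{\bbA_F^\times}$, having the following properties.
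\begin{enumerate}
\item $\pi(\theta)\simeq\pi(\theta')$ if and only if $\theta'\in\{\theta,\theta^\sigma\}$.
\item If $v$ splits in $L$, then $\pi(\theta)_v$ is the irreducible principal series induced from the two components of $\theta_v$.
\item If $v$ is real, $L_v=\mathbb C$ and $\theta_v(z)=z/\abs z$, then $\pi(\theta)_v$ is the discrete series of weight $2$ with trivial central character.
\item If the finite prime $\grp$ does not split in $L$, then $\pi(\theta)_\grp$ depends only on $\theta_\grp$, and it is supercuspidal when $\theta_\grp\neq\theta_\grp^\sigma$. Multiplying $\theta_\grp$ by $\mu\circ\Nm_{L/F}$ twists it by $\mu\circ\det$. If $\grp$ is inert, its conductor exponent is twice that of $\theta_\grp$.
\end{enumerate}
If $\pi(\theta)_v$ is square integrable at every place ramified in $D$, then $\pi(\theta)$ transfers to an automorphic representation $\pi^D(\theta)$ of $D_\bbA^\times$. The local transfer is injective, is the identity where $D$ splits, and commutes with twisting. At a ramified real place it sends the representation in \textup{(3)} to the trivial one.
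\end{thm}

We call the representations $\pi^D(\theta)$ \emph{dihedral}. For $k\geq1$, let $U_\grp(k)$ be the kernel of $\GL_2(O_{F_\grp})\to\GL_2(O_F/\grp^k)$.

\begin{lem}\label{lem:local}
Let $\grp$ be unramified in $L$, put $q=\Nm(\grp)$, and let $k\geq 1$. If $\theta_\grp$ is trivial on $1+\grp^kO_{L_\grp}$, then
\[\dim\pi(\theta)_\grp^{U_\grp(k)}\geq q^k\big(1+\chi(\grp)q^{-1}\big).\]
\end{lem}

\begin{proof}
Write $\pi=\pi(\theta)_\grp$. If $\grp$ splits, then $\pi$ is induced from two characters trivial on $1+\grp^k$. By the Iwasawa decomposition, its space of $U_\grp(k)$-fixed vectors has dimension $\abs{\mathbb P^1(O_F/\grp^k)}=q^k+q^{k-1}$.

Suppose that $\grp$ is inert. The central character $\omega$ of $\pi$ is trivial on $1+\grp^k$. Let $I$ be the group of matrices $\gamma=(\gamma_{ij})\in\GL_2(O_{F_\grp})$ with $\gamma_{21}\in\grp^{2k}$, and let $I'$ be its subgroup defined by $\gamma_{11}\equiv\gamma_{22}\equiv1\pmod{\grp^k}$. Then $I'$ is conjugate to $U_\grp(k)$ by a diagonal matrix, so it suffices to find $I'$-fixed vectors.

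We recall Casselman's theorem \cite{Cas}. If $\pi'$ is an infinite dimensional irreducible representation with central character $\omega'$ and conductor exponent $a\leq 2k$, then
\begin{equation}\label{eq:Cas}
\dim\{w\in\pi'\mid \pi'(\gamma)w=\omega'(\gamma_{22})w\ \text{ for all }\gamma\in I\}=2k-a+1.
\end{equation}
The space is zero if $a>2k$. Now let $\mu$ be a character of $(O_F/\grp^k)^\times$, extended to a unitary character of $F_\grp^\times$. The character $\theta_\grp\cdot(\mu\circ\Nm_{L/F})$ is trivial on $1+\grp^kO_{L_\grp}$. Thus $\pi\otimes\mu$ has conductor exponent at most $2k$ by Theorem~\ref{thm:JL}(4). Apply \eqref{eq:Cas} to this twist, whose central character is $\omega\mu^2$. Since $\det\gamma\equiv\gamma_{11}\gamma_{22}\pmod{\grp^{2k}}$ on $I$, we obtain a nonzero $w_\mu\in\pi$ with
\[\pi(\gamma)w_\mu=\mu(\gamma_{11})^{-1}\,(\omega\mu)(\gamma_{22})\,w_\mu\qquad\text{for all }\gamma\in I.\]
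Each $w_\mu$ is fixed by $I'$. These vectors transform under distinct characters of $I$, so they are linearly independent. There are $q^k-q^{k-1}$ of them.
\end{proof}

\section{Relative units and ray class numbers}\label{sec:ray}

By weak approximation, we may choose $\alpha\in F^\times$ that is positive at $v_0$ and is a nonsquare at every place ramified in $D$. Since $D$ is ramified somewhere, $L:=F(\sqrt\alpha)$ is a field. It remains fixed until the end of Section~\ref{sec:proof}.

The field $L$ has two real places and $d-1$ complex places, so the rank of $O_L^\times$ exceeds that of $O_F^\times$ by one. Fix a unit $\ve\in O_L^\times$ of infinite order with $\ve\ve^\sigma=1$. If $\ve^k\in F$, then $\ve^{2k}=1$ and $k=0$. Therefore
\[Q:=[O_L^\times:O_F^\times\langle\ve\rangle]\]
is finite. Identify $L_{v_0}$ with $\R\times\R$ in such a way that the two components of $\ve$ have absolute values $\rho$ and $\rho^{-1}$, with $\rho>1$. The numbers
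\begin{equation}
u_n:=\frac{\ve^n-\ve^{-n}}{\ve-\ve^{-1}}\qquad(n\geq1)
\end{equation}
are nonzero, integral and fixed by $\sigma$, so they lie in $O_F$.

Let $S$ be a nonempty finite set of finite primes of $F$ that includes those ramified in $L$. Define $\grn_n$ to be the prime-to-$S$ part of the ideal $u_nO_F$. By construction,
\begin{equation}\label{eq:period}
\ve^{2n}\equiv1\pmod{\grn_nO_L}.
\end{equation}

\begin{lem}\label{lem:size}
There are constants $c_1,c_2>0$ and an infinite set $\mathcal N$ of positive integers with bounded gaps such that
\[c_1\rho^n\leq\Nm(\grn_n)\leq c_2\rho^n\qquad\text{for all }n\in\mathcal N.\]
\end{lem}

\begin{proof}
Put $T=S\cup\{v_1,\dots,v_{d-1}\}$ and $r=\abs T$. With the normalized absolute values, the product formula gives
\[\Nm(\grn_n)=\abs{u_n}_{v_0}\prod_{v\in T}\abs{u_n}_v.\]
The ratio $\abs{u_n}_{v_0}/\rho^n$ lies between two positive constants. For each $v\in T$, fix an extension of $\abs{\cdot}_v$ to $L$. Then $\abs\ve_v=1$, because $\ve$ is a unit and $\sigma$ acts as complex conjugation above $v_1,\dots,v_{d-1}$. Hence
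\[\abs{u_n}_v=\abs{\ve^{2n}-1}_v/\abs{\ve^2-1}_v\]
is bounded above, which gives the upper bound for every $n$.

Let $2\delta>0$ be the minimum of $\abs{\ve^{2k}-1}_v$ over $v\in T$ and $1\leq k\leq r$. Let $\mathcal N$ consist of those $n$ with $\abs{\ve^{2n}-1}_v\geq\delta$ for all $v\in T$. The lower bound holds on $\mathcal N$. If $n<n'\leq n+r$ both violated the condition at the same place $v$, then
\[\abs{\ve^{2(n'-n)}-1}_v=\abs{\ve^{2n'}-\ve^{2n}}_v<2\delta,\]
which is impossible. Among any $r+1$ consecutive positive integers, each of the $r$ places thus excludes at most one, and at least one lies in $\mathcal N$.
\end{proof}

For an ideal $\grn\subseteq O_F$, we abbreviate $\Cl_{\grn O_L}(L)$ to $\Cl_\grn(L)$, and likewise for its order.

\begin{lem}\label{lem:ratio}
Let $n\geq1$ and $\grn=\grn_n$. Then
\[\frac{h_\grn(L)}{h_\grn(F)}\geq\frac{h(L)}{2nQ\,h(F)}\,\Nm(\grn)\prod_{\grp\mid\grn}\Big(1-\frac{\chi(\grp)}{\Nm(\grp)}\Big).\]
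\end{lem}

\begin{proof}
For $K\in\{F,L\}$, let $W_K$ be the image of $O_K^\times$ in $(O_K/\grn O_K)^\times$. The usual exact sequence for the ray class group gives
\[h_\grn(K)=h(K)\,\abs{(O_K/\grn O_K)^\times}/\abs{W_K}.\]
From \eqref{eq:period} and the definition of $Q$, we get $\abs{W_L}\leq 2nQ\abs{W_F}$. Every prime dividing $\grn$ is unramified in $L$, so
\[\frac{\abs{(O_L/\grn O_L)^\times}}{\abs{(O_F/\grn)^\times}}=\Nm(\grn)\prod_{\grp\mid\grn}\Big(1-\frac{\chi(\grp)}{\Nm(\grp)}\Big).\qedhere\]
\end{proof}

\begin{ex}
Let $F=\Q$ and let $D$ have discriminant $6$. The primes $2$ and $3$ are inert in $\Q(\sqrt5)$, so we may take $L=\Q(\sqrt5)$ and $\ve=(3+\sqrt5)/2$. Then $u_n$ is the $2n$-th Fibonacci number.
\end{ex}

Next we specify the eigenvalues. For $t\in\R$, define a character of $L_\infty^\times=(\R^\times)^2\times(\mathbb C^\times)^{d-1}$ by
\[\xi_t(x,y,z_1,\dots,z_{d-1}):=\abs{x/y}^{it}\prod_{j=1}^{d-1}\frac{z_j}{\abs{z_j}}.\]

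\begin{defn}\label{defn:Lambda}
Let $\mathcal T$ be the set of $t\in\R$ for which $\xi_t(\ve)$ is a root of unity, and put $\Lambda:=\{1/4+t^2\mid t\in\mathcal T\}$.
\end{defn}

As $\xi_t(\ve)=\rho^{2it}\xi_0(\ve)$, the set $\mathcal T$ is a coset of $(\pi/\log\rho)\Q$ in $\R$. Hence $\Lambda$ is dense in $[1/4,\infty)$. If $F=\Q$, then $\xi_0$ is trivial, so $1/4\in\Lambda$.

\begin{lem}\label{lem:base}
For each $t\in\mathcal T$, there is a Hecke character $\theta_0$ of $L$ with archimedean component $\xi_t$ such that, for every finite prime $\grp$ ramified in $D$, the restriction of $\theta_0$ to $O_{L_\grp}^\times$ is not $\sigma$-invariant.
\end{lem}

\begin{proof}
For each such $\grp$, the automorphism $\sigma$ acts nontrivially on the profinite group $O_{L_\grp}^\times$. We can therefore choose a character $\eta_\grp$ of this group, of finite order, with $\eta_\grp\neq\eta_\grp^\sigma$. Let $\beta$ be the restriction of $\xi_t\prod_\grp\eta_\grp$ to the diagonally embedded group $O_L^\times$. The character $\xi_t$ takes the values $\pm1$ on $O_F^\times$, and $\xi_t(\ve)$ is a root of unity. Since $Q$ is finite, $\beta$ has finite order.

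By Chevalley's theorem \cite{Che}, every subgroup of finite index in $O_L^\times$ contains all units congruent to $1$ modulo some positive integer $b$, and $b$ may be taken prime to any given integer. Apply this to $\ker\beta$, with $b$ prime to the discriminant of $D$. Then $\beta^{-1}$ factors through the image of $O_L^\times$ in $(O_L/bO_L)^\times$, and we extend it to a character $\eta_b$ of $(O_L/bO_L)^\times$. The product $\xi_t\eta_b\prod_\grp\eta_\grp$ is a character of $L_\infty^\times\wh O_L^\times$ that is trivial on $O_L^\times$. It thus defines a character of an open subgroup of finite index in the idele class group. Any extension of it to the whole group serves as $\theta_0$.
\end{proof}

\section{The lower bound for $m(X,\lambda)$}\label{sec:proof}

Fix $t\in\mathcal T$, put $\lambda=1/4+t^2$, and let $\theta_0$ be given by Lemma~\ref{lem:base}. At each place $v$ ramified in $D$, the algebra $L_v$ is a field and $\theta_{0,v}\neq\theta_{0,v}^\sigma$. There is at least one such place. By Theorem~\ref{thm:JL}, the representation $\pi(\theta_0)$ is therefore cuspidal, and $\pi^D(\theta_0)$ exists.

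Let $S$ consist of the finite primes of $F$ that divide $3$, ramify in $D$ or in $L$, or lie below a prime at which $\theta_0$ ramifies. Choose an ideal $\gra\subseteq 3O_F$ whose set of prime divisors is $S$, and which is so divisible that $\pi^D(\theta_0)_\grp$ has a nonzero $U(\gra)_\grp$-fixed vector for every $\grp\in S$. We form the ideals $\grn_n$ of Section~\ref{sec:ray} with this set $S$. Note that $\theta_0$, $S$ and $\gra$ do not depend on $n$.

\begin{prop}\label{prop:key}
Let $n\geq1$ and $\grn=\grn_n$. There is a maximal order $\calO'\subset D$ such that
\begin{equation}\label{eq:key}
m(X(\calO',\gra\grn),\lambda)\geq\frac{h(L)}{2^{d+2}\,Q\,h(F)\Nm(\gra)\,\zeta_F(2)}\cdot\frac{\Nm(\grn)^2}{n}.
\end{equation}
\end{prop}

\begin{proof}
Let $\psi$ be a character of $\Cl_\grn(L)$. As a Hecke character it is trivial on $L_\infty^\times$, and its conductor divides $\grn O_L$. Put $\theta=\theta_0\psi$. Then $\theta$ agrees with $\theta_0$ on $L_\infty^\times$ and on $O_{L_\grp}^\times$ for every $\grp\in S$. In particular, it has both properties stated in Lemma~\ref{lem:base}, so $\pi^D(\theta)$ exists. We estimate its space of $U_\infty U(\gra\grn)$-fixed vectors one place at a time.

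At $v_0$, the local component is the principal series induced from $(\abs\cdot^{it},\abs\cdot^{-it})$. It has a nonzero vector fixed by $\R^\times\mathrm{SO}(2)$, on which the Laplacian acts by $1/4+t^2=\lambda$. At the other real places the local component is trivial.

Suppose that $\grp\in S$, so that $\psi_\grp$ is unramified. If $\grp$ does not split in $L$, then $\psi_\grp=\mu\circ\Nm_{L/F}$ for an unramified character $\mu$ of $F_\grp^\times$. In this case $\pi^D(\theta)_\grp$ is an unramified twist of $\pi^D(\theta_0)_\grp$. If $\grp$ splits in $L$, then $D$ splits at $\grp$, and the two representations are principal series whose inducing characters agree on units. In both cases their restrictions to $\calO_\grp^\times$ are isomorphic. Hence $\pi^D(\theta)_\grp$ has a nonzero $U(\gra)_\grp$-fixed vector.

Suppose that $\grp\notin S$. Then $D$, $L$ and $\theta_0$ are unramified at $\grp$. If $\grp\nmid\grn$, the local component is spherical. If $\grp^k$ exactly divides $\grn$ with $k\geq1$, then Lemma~\ref{lem:local} applies.

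It follows that $\pi^D(\theta)$ contributes to $E(\gra\grn,\lambda)$ a subspace of dimension at least $\Nm(\grn)\prod_{\grp\mid\grn}(1+\chi(\grp)/\Nm(\grp))$. By Theorem~\ref{thm:JL}(1), the $h_\grn(L)$ choices of $\psi$ give at least $h_\grn(L)/2$ pairwise nonisomorphic representations. Their contributions are linearly independent, so
\begin{equation}\label{eq:total}
\dim E(\gra\grn,\lambda)\geq\frac{h_\grn(L)}2\,\Nm(\grn)\prod_{\grp\mid\grn}\Big(1+\frac{\chi(\grp)}{\Nm(\grp)}\Big).
\end{equation}

The narrow ray class group of $F$ modulo $\gra\grn$ surjects onto $\Cl_\grn(F)$, and the kernel is a quotient of $\{\pm1\}^d\times(O_F/\gra)^\times$. Thus $h^+_{\gra\grn}(F)\leq2^d\Nm(\gra)h_\grn(F)$. From Lemma~\ref{lem:component}, \eqref{eq:total} and Lemma~\ref{lem:ratio}, we get a maximal order $\calO'$ with
\[m(X(\calO',\gra\grn),\lambda)\geq\frac{h(L)}{2^{d+2}\,Q\,h(F)\Nm(\gra)}\cdot\frac{\Nm(\grn)^2}{n}\prod_{\grp\mid\grn}\Big(1-\frac1{\Nm(\grp)^2}\Big).\]
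The last product is at least $\zeta_F(2)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda$ as in Definition~\ref{defn:Lambda}, and keep the notation above. Let $\calO'$ be any maximal order and $\grn=\grn_n$. Since $\grn$ is prime to $\gra$ and to the discriminant of $D$, strong approximation gives $\calO'^1(\gra)/\calO'^1(\gra\grn)\simeq\SL_2(O_F/\grn)$. Consequently,
\begin{equation}\label{eq:genus}
g(X(\calO',\gra\grn))-1=\big(g(X(\calO',\gra))-1\big)\,\Nm(\grn)^3\prod_{\grp\mid\grn}\Big(1-\frac1{\Nm(\grp)^2}\Big).
\end{equation}
There are finitely many conjugacy classes of maximal orders, and conjugate orders give isometric surfaces. Hence the genus in \eqref{eq:genus} lies between two positive multiples of $\Nm(\grn)^3$, with constants independent of $n$ and $\calO'$.

Let $n_1<n_2<\cdots$ be the elements of the set $\mathcal N$ in Lemma~\ref{lem:size}, and let $X_j$ be the surface provided by Proposition~\ref{prop:key} for $n=n_j$. Then
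\[g_j\asymp\rho^{3n_j},\qquad \log g_j\asymp n_j,\qquad m(X_j,\lambda)\gg\rho^{2n_j}/n_j,\]
with implied constants independent of $j$. This proves \eqref{eq:main} and shows that $g_j\to\infty$. The differences $n_{j+1}-n_j$ are bounded, and so are the ratios $g_{j+1}/g_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Let $\Gamma\backslash\calH$ be a closed arithmetic surface. By definition, after conjugation $\Gamma$ is commensurable in $\mathrm{PSL}_2(\R)$ with the image of the norm one group of a maximal order in some $D$ as above. Apply Theorem~\ref{thm:main} to $D$, and write $X_j=\Gamma_j\backslash\calH$. We may take the orders that define the $X_j$ from a fixed finite set of representatives of the conjugacy classes. Each $\Gamma_j$ then lies in one of finitely many groups commensurable with $\Gamma$, so $[\Gamma_j:\Gamma_j\cap\Gamma]$ is bounded. The surface $(\Gamma_j\cap\Gamma)\backslash\calH$ covers both $\Gamma\backslash\calH$ and $X_j$. Its genus is comparable with $g_j$, and its $\lambda$-eigenspace contains that of $X_j$. This proves the first assertion.

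For the second, let $F=\Q(\cos(2\pi/7))$ and let $D$ be unramified at all finite primes. The maximal orders of $D$ are all conjugate, and their norm one groups modulo $\pm1$ are $(2,3,7)$ triangle groups \cite{Tak}. Each $\Gamma_j$ is a torsion free normal subgroup of finite index in such a group, so $X_j$ is a Hurwitz surface.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Selberg}]
Apply Theorem~\ref{thm:main} with $F=\Q$ and $\lambda=1/4$. By the Jacquet--Langlands correspondence, every positive eigenvalue of $X_j$ is the eigenvalue of a Maass cusp form for a congruence subgroup of $\SL_2(\Z)$. Selberg's conjecture gives $\lambda_1(X_j)\geq1/4$, and equality holds since $m(X_j,1/4)>0$. Given $x\geq g_1$, take the largest $j$ with $g_j\leq x$. Then $g_j>x/C$, and the assertion follows from \eqref{eq:main}.
\end{proof}

\section{The upper bound for the dihedral part}\label{sec:sharp}

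One might hope to improve the exponent by letting the quadratic extension vary with the level. We close by showing that this gains at most a factor $g^{o(1)}$ when $F=\Q$. Fix a positive multiple $M$ of $3$ and of the discriminant of $D$. For $N$ prime to $M$, let $E^{\mathrm{dih}}(MN,\lambda)\subseteq E(MN,\lambda)$ be the subspace spanned by the contributions of all dihedral representations, for all quadratic fields $L$. The space $Z(MN)$ has $\varphi(MN)$ components, each of genus $\asymp N^3$.

\begin{prop}
For every $\delta>0$ and every $\lambda\geq1/4$, we have
\[\dim E^{\mathrm{dih}}(MN,\lambda)/\varphi(MN)\ll_{M,\delta}N^{2+\delta}.\]
\end{prop}

\begin{proof}
Write $\lambda=1/4+t^2$, and suppose that $\pi^D(\theta)$ contributes. Its archimedean component has a vector fixed by $\R^\times\mathrm{SO}(2)$. This forces $L$ to be real and $\theta_\infty(x,y)$ to equal $\abs{x/y}^{\pm it}$ or $\abs{x/y}^{\pm it}\operatorname{sgn}(xy)$.

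A generic irreducible representation of $\GL_2(\Q_p)$ with a nonzero $U_p(k)$-fixed vector has conductor exponent at most $2k$ \cite{MY}. At a prime $p$ ramified in $D$, only finitely many irreducible representations of $D_p^\times$, up to unramified twist, have a $U(M)_p$-fixed vector, and they are finite dimensional. So the conductor of $\pi(\theta)$ divides $M'N^2$ for an integer $M'$ independent of $N$. This conductor equals $d_L\Nm(\grf)$, where $d_L$ is the discriminant of $L$ and $\grf$ is the conductor of $\theta$. By the divisor bound, there are $O(N^{\delta})$ possible pairs $(L,\grf)$. Minkowski's bound gives $h(L)\leq d_L$. Hence each pair accounts for at most
\[4h_\grf(L)\leq4h(L)\Nm(\grf)\leq 4M'N^2\]
characters.

It remains to bound the contribution of one representation. Let $p^k$ exactly divide $MN$, with $k\geq 1$ and $p$ split in $D$, and use the notation of the proof of Lemma~\ref{lem:local}. The space of $I'$-fixed vectors decomposes under the abelian group $I/I'$. Since the central character is fixed, at most $p^k$ characters of $I/I'$ occur. Each eigenspace is a space of the form \eqref{eq:Cas} for a twist of $\pi(\theta)_p$, so its dimension is at most $2k+1$. Taking the product over all primes, we see that one representation contributes $O(N^{1+\delta})$ dimensions. Therefore $\dim E^{\mathrm{dih}}(MN,\lambda)\ll N^{3+2\delta}$. As $\varphi(MN)\gg N^{1-\delta}$ and $\delta$ is arbitrary, the proposition follows.
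\end{proof}

\end{document}
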